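\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem*{thmupper}{Theorem \ref{thm:upper}}
\newtheorem*{thmlower}{Theorem \ref{thm:lower}}
\newtheorem*{thmlarge}{Theorem \ref{thm:large}}
\newtheorem*{thmorders}{Theorem \ref{thm:orders}}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[The growth of the quadratic Waring number]{Sums of squares of integral linear forms and the growth of the quadratic Waring number}
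\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quadratic Waring problem, which goes back to Mordell and Ko, asks for the least number $g(n)$ such that every sum of squares of integral linear forms in $n$ variables is a sum of $g(n)$ such squares. We prove that $g(n)=n^{2+o(1)}$. More precisely, up to absolute constants, $g(n)$ lies between $n^2/(\log n)^2$ and $n^2\log n$. The best earlier bounds known to us are linear from below and $e^{O(\sqrt n)}$ from above. We also obtain a polynomial lower bound in the Conway--Sloane problem on integral coordinates for lattices, and show that in every totally real number field of degree $d$ the largest Pythagoras number of an order is $d^{2+o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

A quadratic form $Q(x)=x^TGx$ in $n$ variables is \emph{integral} if $G$ is a symmetric matrix with integer entries. We say that $Q$ is a \emph{sum of $m$ squares} if
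\[ Q=\ell_1^2+\cdots+\ell_m^2, \]
where the $\ell_i$ are linear forms with integer coefficients, possibly zero. For positive definite $Q$ this means that the lattice $(\Z^n,Q)$ embeds isometrically in $\Z^m$. By Lagrange's theorem, every positive integral form in one variable is a sum of four squares. Mordell \cite{Mor30} and Ko \cite{Ko37} extended this to $n\le 5$ variables, with $n+3$ squares. In six variables the form of the root lattice $E_6$ is not a sum of squares at all \cite{Mor37}. One therefore restricts attention to the forms that are.

\begin{definition}
The \emph{quadratic Waring number} $g(n)$ is the least integer such that every form in $n$ variables that is a sum of squares is a sum of $g(n)$ squares.
\end{definition}

The function $g$ is non-decreasing. It does not change if only positive definite forms are allowed, since a degenerate sum of squares is equivalent to a definite one in fewer variables, to which the squares of the missing variables can be added.

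The rate of growth of $g(n)$ has remained open. In this paper we determine it up to logarithmic factors.

\begin{thm}\label{thm:upper}
For every $n\ge1$ we have $g(n)\le 512\,n^2\log_2(2n)$.
\end{thm}

\begin{thm}\label{thm:lower}
For every $n\ge 2^{30}$ we have
\[ g(n)\ge \frac{n^2}{3200\,(\log_2 n)^2}. \]
\end{thm}

In particular $\log g(n)/\log n\to2$. The two bounds differ by a factor of order $(\log n)^3$, and we do not determine the exact order of magnitude; see Question \ref{q:order}.

The proof of Theorem \ref{thm:upper} also shows that forms which are large enough are automatically sums of squares, with far fewer terms. The \emph{minimum} of a positive definite form is its least value on $\Z^n\setminus\{0\}$.

\begin{thm}\label{thm:large}
Let $Q$ be a positive definite integral form in $n$ variables. Assume that either
\begin{enumerate}[a)]
\item the minimum of $Q$ is at least $512\,n^3\log_2(2n)$, or
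\item $Q=sQ_0$ for an integral form $Q_0$ and an integer $s\ge512\,n^2\log_2(2n)$.
\end{enumerate}
Then $Q$ is a sum of at most $11\,n\log_2(2n)$ squares.
\end{thm}

\begin{remark}\label{rem:CS}
Conway and Sloane \cite{CS89} defined $\phi(s)$ as the least $n$ for which there is a positive definite integral form $Q_0$ in $n$ variables such that $sQ_0$ is not a sum of squares. Part b) gives $\phi(s)\ge c\sqrt{s/\log s}$ for $s\ge2$, with an absolute constant $c>0$.
\end{remark}

Our last result concerns number fields. The \emph{Pythagoras number} of a commutative ring is the least $m$ such that every sum of squares in the ring is a sum of $m$ squares.

\begin{thm}\label{thm:orders}
Let $\K$ be a totally real number field of degree $d\ge3$, and let $P(\K)$ be the largest Pythagoras number of an order in $\K$. Then
\[ g(d-2)\le P(\K)\le g(d). \]
Hence $P(\K)=d^{2+o(1)}$ as $d\to\infty$, uniformly in $\K$.
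\end{thm}

\subsection{Previous work}
We have $g(n)=n+3$ for $n\le5$ by \cite{Mor30,Ko37}, and $g(6)=10$ by Kim and Oh \cite{KO97}. Icaza \cite{Ica96} gave an explicit upper bound for all $n$, based on the theorem of Hsia, Kitaoka and Kneser \cite{HKK78} on the representation of forms with large minimum. Kim and Oh \cite{KO05} improved it to $O(3^{n/2}n\log n)$. The closest earlier work is that of Beli, Chan, Icaza and Liu \cite{BCIL19}, who used a balanced version of Korkine--Zolotarev reduction to prove
\[ g(n)=O\big(e^{\kappa\sqrt n}\big)\qquad\text{for every }\kappa>4+2\sqrt2. \]
To our knowledge this is the best previous upper bound, and all previous lower bounds are linear in $n$. Conway and Sloane proved that $\phi(s)=O(s)$. In the other direction, the method of \cite{BCIL19} gives a lower bound for $\phi(s)$ of order $(\log s)^2$.

Scharlau \cite{Sch80} showed that the Pythagoras numbers of totally real orders are unbounded. Kala and Yatsyna \cite{KY21} bounded them in terms of the degree, and the inequality $P(\K)\le g(d)$ in Theorem \ref{thm:orders} is theirs. Kr\'asensk\'y and Yatsyna \cite{KrY23} showed more generally that the analogue of $g(n)$ for the ring of integers of $\K$ is at most $g(dn)$. By Theorem \ref{thm:upper}, it is therefore $O(d^2n^2\log(2dn))$.

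\subsection{Idea of the proof}
Our starting point is Yazdi's quantitative version \cite{Yaz22} of Lind's theorem on Perron numbers \cite{Lin84}, which builds on an argument of Thurston \cite{Thu14}. There one wants a small non-negative integral matrix with a given spectral radius. Yazdi first solves the problem over $\R$, by a cone that is mapped strictly inside itself. He then moves the generators of the cone to lattice points. The covering radius bounds the displacement, and the room left inside the cone absorbs it.

We apply this method to the cone of positive semidefinite forms. Over $\R$, completing the square writes $Q$ as $\sum d_jy_j^2$. We eliminate the variables one at a time, and replace each real square by a short block of integral squares. The possible blocks form a coset of a lattice with small covering radius. Rounding to this coset leaves an error, which is subtracted from the remaining form; see \textbf{Steps 1--3} in Section \ref{sec:upper}. Rounding to a nearest point would already give a polynomial bound. Rounding at random saves a further factor of $n$: the total error is at most $Q/2$ as soon as all the $d_j$ exceed a constant times $n\log n$; see \textbf{Step 4}. If instead some $d_k$ is small, then few terms of any representation of $Q$ involve the first $k$ variables, and we can use induction.

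For the lower bound, we show that a sum of squares of random sparse linear forms nearly determines its terms. There are then more such sums than there are short integer matrices with few rows.

Several ingredients come from elsewhere. The division into large forms, which are treated directly, and the remaining ones, which are treated by induction, is used in \cite{Ica96,KO05,BCIL19}. Our coordinates are dual to a Korkine--Zolotarev basis; see \cite{LLS90}. The rounding is a random version of Babai's nearest plane method \cite{Bab86}, in the spirit of Klein \cite{Kle00}. Ducas, Galbraith, Prest and Yu \cite{DGPY20} combined powers of a base with Lagrange's theorem to write matrices with a dominant scalar part as integral Gram matrices, and Lemma \ref{lem:digits} uses the same device. Summing over clique covers, as in Lemma \ref{lem:compatible}, is standard for random intersection graphs \cite{KSS99}.

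\subsection{Plan of the paper}
Section \ref{sec:prelim} collects the facts about lattices that we need. Theorems \ref{thm:upper} and \ref{thm:large} are proved in Section \ref{sec:upper}, Theorem \ref{thm:lower} in Section \ref{sec:lower}, and Theorem \ref{thm:orders} in Section \ref{sec:orders}. We end with some questions in Section \ref{sec:questions}.

\section{Preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the standard norm on $\R^t$. The trace $\tr Q$ of a form is the trace of its matrix. For real forms, $Q'\le Q$ means that $Q-Q'$ is positive semidefinite.

\subsection{Lattice points}
A \emph{lattice} is a discrete subgroup of a Euclidean space, and its \emph{determinant} is the Gram determinant of a basis. Minkowski's convex body theorem implies that a lattice of rank $k\ge1$ and determinant $\Delta$ contains a non-zero vector $v$ with
\begin{equation}\label{eq:minkowski}
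\|v\|^2\le k\,\Delta^{1/k}.
\end{equation}

\begin{definition}
A lattice has \emph{mesh at most $\beta$} if it has a basis $f_1,\dots,f_k$ whose Gram--Schmidt vectors satisfy $\|f_i^*\|^2\le\beta$ for all $i$.
\end{definition}

Such a lattice has covering radius at most $\frac12\sqrt{k\beta}$. The next proposition refines this bound by controlling the rounding error in each direction separately.

\begin{prop}\label{prop:rounding}
Let $\Gamma$ be a lattice of mesh at most $\beta$, and let $w$ lie in its real span. There is a random element $E$ of $w+\Gamma$, taking finitely many values, such that every linear functional $\varphi$ on the ambient space satisfies
\[ \Ex\, e^{\varphi(E)}\le e^{\beta\|\varphi\|^2/8}. \]
\end{prop}

\begin{proof}
Start from $w$, and do the following for $i=k,k-1,\dots,1$. Let $c$ be the coefficient of $f_i^*$ in the current vector. Subtract either $\lfloor c\rfloor f_i$ or $(\lfloor c\rfloor+1)f_i$, with the probabilities that give the new coefficient $\xi_i$ mean zero. This does not affect the coefficients of $f_j^*$ for $j>i$. We end with $E=\sum\xi_if_i^*\in w+\Gamma$.

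Given the earlier choices, $\xi_i$ has mean zero and lies in an interval of length one. By Hoeffding's lemma \cite{Hoe63}, the conditional expectation of $e^{\theta\xi_i}$ is at most $e^{\theta^2/8}$ for every real $\theta$. Therefore
\[ \Ex\,e^{\varphi(E)}\le\exp\Big(\frac18\sum_i\varphi(f_i^*)^2\Big)\le e^{\beta\|\varphi\|^2/8}, \]
where the last step uses the orthogonality of the $f_i^*$.
\end{proof}

\begin{lem}\label{lem:tensor}
If $\Gamma$ and $\Gamma'$ have mesh at most $\beta$ and $\beta'$, then $\Gamma\otimes\Gamma'$ has mesh at most $\beta\beta'$.
\end{lem}

\begin{proof}
Take bases $(f_i)$ and $(h_j)$ as in the definition, and order the vectors $f_i\otimes h_j$ lexicographically. They are obtained from the orthogonal vectors $f_i^*\otimes h_j^*$ by a unitriangular matrix. Hence the latter are their Gram--Schmidt vectors.
\end{proof}

\begin{lem}\label{lem:digits}
Let $N\ge1$, $B\ge2$ and $t\ge5+\lfloor\log N/\log B^2\rfloor$ be integers. There is a vector $a=(a_0,\dots,a_{t-1})\in\Z^t$ with $a_0=1$ and $|a|^2=N$ such that the lattice $a^\perp\cap\Z^t$ has mesh at most $1+B^2$.
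\end{lem}

\begin{proof}
Let $p\ge0$ be maximal with $1+B^2+\cdots+B^{2p}\le N$. Then $p+5\le t$. The remainder is less than $B^{2p+2}$, and by Lagrange's theorem it equals $c_1^2+c_2^2+c_3^2+c_4^2$ with $c_i\in\Z$. Set
\[ a=(1,B,\dots,B^p,c_1,c_2,c_3,c_4,0,\dots,0), \]
and $S_i=a_0^2+\cdots+a_i^2$. By construction, $a_i^2\le B^2S_{i-1}$ for all $i\ge1$.

Let $e_0,\dots,e_{t-1}$ be the standard basis. The vectors $e_i-a_ie_0$ with $1\le i<t$ form a basis of $a^\perp\cap\Z^t$. The first $i$ of them have Gram matrix $I+(a_ja_{j'})_{1\le j,j'\le i}$, whose determinant is $S_i$. So the $i$th Gram--Schmidt vector has squared length $S_i/S_{i-1}\le1+B^2$.
\end{proof}

\begin{lem}\label{lem:count}
Let $N$ and $W$ be positive integers with $W\le2N$. The number of $z\in\Z^N$ with $|z|^2=W$ is at most $(4eN/W)^W$.
\end{lem}

\begin{proof}
Put $\tau=W/(4N)\le1/2$. Then $\sum_{k\in\Z}\tau^{k^2}\le1+4\tau\le e^{4\tau}$. The number in question is at most $\tau^{-W}\sum_{z\in\Z^N}\tau^{|z|^2}\le\tau^{-W}e^{4\tau N}=(4eN/W)^W$.
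\end{proof}

\subsection{Reduced coordinates}
Let $Q$ be a positive definite form on $\R^n$. Let $b_1,\dots,b_n$ be a basis of $\Z^n$, let $x_1,\dots,x_n$ be the corresponding coordinates, and put $L_k=\Z b_1+\cdots+\Z b_k$. Completing the square gives
\begin{equation}\label{eq:lagrange}
Q=\sum_{j=1}^n d_jy_j^2,\qquad y_j=x_j+\sum_{i>j}u_{ji}x_i,
\end{equation}
with real coefficients. We call the positive numbers $d_j$ the \emph{pivots}. The minimum of $Q$ on the affine space $b_k+\R b_1+\cdots+\R b_{k-1}$ is $d_k$, and the determinant of $(L_k,Q)$ is $d_1\cdots d_k$.

Give the linear forms on $L_k\otimes\R$ the Euclidean norm dual to $Q$,
\[ \|\ell\|_k=\max\{\ell(v) : v\in L_k\otimes\R,\ Q(v)=1\}. \]
The restrictions of $y_1,\dots,y_k$ are orthogonal for this norm, with $\|y_j\|_k^2=1/d_j$. By \eqref{eq:lagrange}, the Gram--Schmidt vectors of the sequence $x_k,x_{k-1},\dots,x_1$ are $y_k,y_{k-1},\dots,y_1$. In particular $\|x_k\|_k^2=1/d_k$.

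\begin{definition}
The coordinates are \emph{reduced} if, for every $k$, the restriction of $x_k$ is a shortest non-zero integral linear form on $L_k$.
\end{definition}

Reduced coordinates exist. Indeed, a shortest non-zero integral form on $\Z^n$ is primitive. Let $L_{n-1}$ be its kernel, choose $b_n$ on which it takes the value $1$, and repeat with $L_{n-1}$.

\begin{lem}\label{lem:reduced}
Assume that the coordinates are reduced, and put $\delta_l=\min\{d_j : j\ge l\}$.
\begin{enumerate}[a)]
\item For $0\le i<k\le n$ we have $d_{i+1}\cdots d_k\le\big((k-i)d_k\big)^{k-i}$.
\item We have $\prod_{l=1}^n(d_l/\delta_l)\le n^n$.
\item If $Q=\ell_1^2+\cdots+\ell_m^2$ with integral linear forms $\ell_i$, then at most $kd_k$ of the $\ell_i$ have non-zero restriction to $L_k$.
\end{enumerate}
\end{lem}

\begin{proof}
\begin{enumerate}[a)]
\item The integral forms on $L_k$ that vanish on $L_i$ make up a lattice with basis $x_k,\dots,x_{i+1}$. Its determinant is $(d_{i+1}\cdots d_k)^{-1}$, and its non-zero vectors have squared length at least $1/d_k$. Apply \eqref{eq:minkowski}.
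\item The sequence $\delta_l$ is non-decreasing. Split $\{1,\dots,n\}$ into maximal intervals on which it is constant. On such an interval $\{i+1,\dots,k\}$ its value is $d_k$. By a), this interval contributes at most $(k-i)^{k-i}\le n^{k-i}$ to the product.
\item Let $v_1,\dots,v_k$ be a $Q$-orthonormal basis of $L_k\otimes\R$. Then
\[ \sum_i\|\ell_i\|_k^2=\sum_i\sum_j\ell_i(v_j)^2=\sum_jQ(v_j)=k. \]
Each non-zero term on the left is at least $1/d_k$.\qedhere
\end{enumerate}
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{sec:upper}

Throughout this section,
\[ h=\log_2(2n),\qquad D=D(n)=512\,nh. \]
The main work is in the following statement.

\begin{prop}\label{prop:deep}
Let $Q$ be a positive definite integral form in $n$ variables. If all the pivots of $Q$ in some reduced coordinates are at least $D$, then $Q$ is a sum of at most $11\,nh$ squares.
\end{prop}

\begin{proof}
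Use the notation of \eqref{eq:lagrange} and Lemma \ref{lem:reduced}. Let $V^*$ be the space of linear forms on $\R^n$, with the norm $\|\cdot\|_n$. An element $F$ of $\R^t\otimes V^*$ is a vector of $t$ linear forms, and $|F|^2$ denotes the quadratic form that is the sum of their squares. We call $F$ integral if all its entries are integral.

\medskip
\textbf{Step 1: Choosing the sizes of the blocks.}
\medskip

For $1\le l\le n$, set
\[ B_l=\Big\lfloor\sqrt{\delta_l/D}\Big\rfloor+1,\qquad t_l=5+\Big\lfloor\frac{\log d_l}{\log B_l^2}\Big\rfloor,\qquad T=t_1+\cdots+t_n. \]
Since $\delta_l\ge D$, we have $B_l\ge2$ and $\delta_l/D<B_l^2\le4\delta_l/D$. In particular
\begin{equation}\label{eq:mesh}
\frac{1+B_l^2}{\delta_l}\le\frac5D.
\end{equation}
Write $d_l=(\delta_l/D)\cdot(d_l/\delta_l)\cdot D$. The first factor is less than $B_l^2$, the other two are at least $1$, and $B_l^2\ge4$. Hence
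\[ t_l\le6+\log_4(d_l/\delta_l)+\log_4D. \]
By Lemma \ref{lem:reduced} b), it follows that $T\le n\big(6+\log_4(nD)\big)$. Either $h=1$ or $h\ge2$, so $\log_2h\le h-1$ and
\[ \log_2(nD)=9+2(h-1)+\log_2h\le6+3h. \]
Therefore
\begin{equation}\label{eq:T}
T\le n(9+1.5\,h)\le10.5\,nh.
\end{equation}

\medskip
\textbf{Step 2: Eliminating one variable.}
\medskip

\begin{lem}\label{lem:eliminate}
Let $P$ be an integral form in $x_l,\dots,x_n$, and assume that $N=P(b_l)$ satisfies $0<N\le d_l$. There are a real linear form $z\in x_l+\R x_{l+1}+\cdots+\R x_n$ and random elements $E,F\in\R^{t_l}\otimes V^*$, taking finitely many values, with the following properties.
\begin{enumerate}[a)]
\item $F$ is integral, and $|F|^2=Nz^2+|E|^2$.
\item $P-|F|^2$ is an integral form in $x_{l+1},\dots,x_n$.
\item For all $u\in\R^{t_l}$ and all $v\in\R^n$ with $Q(v)=1$,
\[ \Ex\,e^{\langle u,E(v)\rangle}\le\exp\Big(\frac{5|u|^2}{8D}\Big). \]
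\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda=\Z x_{l+1}+\cdots+\Z x_n\subset V^*$. Since $P$ is integral, $N$ is an integer and
\[ P=Nx_l^2+2x_l\psi+(\text{a form in }x_{l+1},\dots,x_n) \]
for some $\psi\in\Lambda$. Put $z=x_l+\psi/N$. Then $P-Nz^2$ involves only $x_{l+1},\dots,x_n$.

Let $a\in\Z^{t_l}$ be given by Lemma \ref{lem:digits} for $N$ and $B_l$, and consider the lattice
\[ \Gamma=(a^\perp\cap\Z^{t_l})\otimes\Lambda. \]
The basis $x_n,\dots,x_{l+1}$ of $\Lambda$ has Gram--Schmidt vectors $y_n,\dots,y_{l+1}$, so $\Lambda$ has mesh at most $1/\delta_l$. By Lemma \ref{lem:tensor} and \eqref{eq:mesh}, $\Gamma$ has mesh at most $5/D$.

Define $w=(e_0-a/N)\otimes\psi$. As $a_0=1$ and $|a|^2=N$, the vector $e_0-a/N$ is orthogonal to $a$. So $w$ lies in the real span of $\Gamma$. Let $E\in w+\Gamma$ be given by Proposition \ref{prop:rounding}, and set
\[ F=a\otimes z+E. \]
The element $a\otimes z+w=a\otimes x_l+e_0\otimes\psi$ is integral, and hence so is $F$. The values of $E$, as a map on $\R^n$, are orthogonal to $a$, which gives $|F|^2=Nz^2+|E|^2$. This proves a).

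The form $P-|F|^2$ is integral. It equals $(P-Nz^2)-|E|^2$, and neither term involves $x_1,\dots,x_l$. This proves b). Finally, the functional $E\mapsto\langle u,E(v)\rangle$ on $\R^{t_l}\otimes V^*$ has norm $|u|$, so c) follows from Proposition \ref{prop:rounding}.
\end{proof}

\medskip
\textbf{Step 3: Eliminating the variables in turn.}
\medskip

We define a random process with $n$ stages, starting from $P_1=Q$. At the beginning of stage $l$, unless the process has stopped, we have
\begin{equation}\label{eq:stage}
Q=\sum_{i<l}|F_i|^2+P_l,\qquad |F_i|^2=N_iz_i^2+|E_i|^2.
\end{equation}
Here the $F_i$ are integral, $z_i\in x_i+\R x_{i+1}+\cdots+\R x_n$, $N_i>0$, and $P_l$ is an integral form in $x_l,\dots,x_n$. We test whether
\begin{equation}\label{eq:test}
\sum_{i<l}|E_i|^2\le\frac12Q.
\end{equation}
If \eqref{eq:test} fails, the process stops, and we set $E_j=0$ for all $j\ge l$.

Suppose that \eqref{eq:test} holds, and put $N_l=P_l(b_l)$. By \eqref{eq:stage}, the form
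\[ R=Q-\sum_{i<l}|E_i|^2=\sum_{i<l}N_iz_i^2+P_l \]
satisfies $Q/2\le R\le Q$. On the affine space $b_l+\R b_1+\cdots+\R b_{l-1}$, the form $P_l$ is constant with value $N_l$. The forms $z_1,\dots,z_{l-1}$ have a common zero there, because they are triangular. So the minimum of $R$ on this space is $N_l$, while that of $Q$ is $d_l$. Hence
\[ d_l/2\le N_l\le d_l. \]
We may thus apply Lemma \ref{lem:eliminate} to $P_l$, with fresh random choices. This gives $z_l$, $E_l$ and $F_l$. With $P_{l+1}=P_l-|F_l|^2$, the identities \eqref{eq:stage} hold for $l+1$.

If the process never stops, then $P_{n+1}$ is a form in no variables. In that case $Q=\sum_{l}|F_l|^2$ is a sum of $T$ squares. By \eqref{eq:T}, it only remains to show that this has positive probability.

\medskip
\textbf{Step 4: Showing that the error stays inside the cone.}
\medskip

Stack $E_1,\dots,E_n$ into one linear map $\mathbf E\colon(\R^n,Q)\to\R^T$. If its operator norm satisfies $\|\mathbf E\|^2\le1/2$, then \eqref{eq:test} holds for every $l$, and the process does not stop.

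Fix $v\in\R^n$ with $Q(v)=1$ and a unit vector $u=(u_1,\dots,u_n)\in\R^T$, where $u_l\in\R^{t_l}$. Let $\theta>0$. Given the stages before $l$, the conditional expectation of $e^{\theta\langle u_l,E_l(v)\rangle}$ is at most $\exp(5\theta^2|u_l|^2/(8D))$. This is Lemma \ref{lem:eliminate} c) if the process is running, and it is trivial if the process has stopped. Hence
\[ \Ex\,e^{\theta\langle u,\mathbf Ev\rangle}\le\exp\Big(\frac{5\theta^2}{8D}\Big). \]
Markov's inequality with $\theta=4D/(5\sqrt8)$ gives
\[ \mathbb P\big(\langle u,\mathbf Ev\rangle\ge1/\sqrt8\big)\le e^{-D/20}. \]

The unit sphere of a $k$-dimensional Euclidean space has a $\frac14$-net with at most $9^k$ points. The operator norm $\|\mathbf E\|$ is at most twice the maximum of $\langle u,\mathbf Ev\rangle$ for $u$ and $v$ in such nets; see \cite[Sections 4.2 and 4.4]{Ver18}. By \eqref{eq:T} we have $T+n\le11.5\,nh$, and $\log9<2.2$. Therefore
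\[ \mathbb P\big(\|\mathbf E\|^2>1/2\big)\le9^{T+n}e^{-D/20}\le\exp(25.3\,nh-25.6\,nh)<1. \]
This completes the proof of Proposition \ref{prop:deep}.
\end{proof}

\begin{thmupper}
For every $n\ge1$ we have $g(n)\le512\,n^2\log_2(2n)$.
\end{thmupper}

\begin{proof}
We prove $g(n)\le nD(n)$ by induction on $n$, the case of no variables being trivial. Let $Q=\ell_1^2+\cdots+\ell_m^2$ be a sum of squares in $n$ variables. If $Q$ is degenerate, then the $\ell_i$ vanish on a common primitive vector of $\Z^n$. After a change of basis they involve only $n-1$ variables, and the induction hypothesis applies.

Otherwise choose reduced coordinates for $Q$. If all the pivots are at least $D(n)$, then Proposition \ref{prop:deep} applies, and $11\,nh\le nD(n)$. So assume that $d_k<D(n)$ for some $k$. By Lemma \ref{lem:reduced} c), fewer than $kD(n)$ of the $\ell_i$ are non-zero on $L_k$. We keep these terms. The other $\ell_i$ involve only $x_{k+1},\dots,x_n$. Since $D$ is increasing, the induction hypothesis lets us rewrite the sum of their squares with at most $(n-k)D(n)$ terms. In total we have used at most $nD(n)$ squares.
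\end{proof}

\begin{thmlarge}
Let $Q$ be a positive definite integral form in $n$ variables. Assume that either
\begin{enumerate}[a)]
\item the minimum of $Q$ is at least $512\,n^3\log_2(2n)$, or
\item $Q=sQ_0$ for an integral form $Q_0$ and an integer $s\ge512\,n^2\log_2(2n)$.
\end{enumerate}
Then $Q$ is a sum of at most $11\,n\log_2(2n)$ squares.
\end{thmlarge}

\begin{proof}
Choose reduced coordinates, and let $\Delta_k=d_1\cdots d_k$ be the determinant of $(L_k,Q)$. In both cases $\Delta_k^{1/k}\ge nD$. In case a) this follows from \eqref{eq:minkowski}. In case b) it holds because $\Delta_k$ is a positive integer multiple of $s^k$. Lemma \ref{lem:reduced} a) with $i=0$ now gives $d_k\ge\Delta_k^{1/k}/k\ge D$ for all $k$, and we apply Proposition \ref{prop:deep}.
\end{proof}

\section{Forms that need many squares}\label{sec:lower}

Fix an integer $r\ge25$, and set
\[ q=2^r,\qquad M=q^2/4. \]
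We work with $rq$ variables $x_{i,c}$, where $1\le i\le r$ and $1\le c\le q$. A \emph{word} is an element $w$ of $\{1,\dots,q\}^r$. To a word, and to a sequence $\mathbf w=(w^1,\dots,w^M)$ of words, we associate the forms
\[ \ell_w=\sum_{i=1}^rx_{i,w_i},\qquad Q_{\mathbf w}=\sum_{j=1}^M\ell_{w^j}^2. \]
Note that $\tr Q_{\mathbf w}=rM$. Call a word $z$ \emph{compatible} with a form if, for all $i<i'$, the monomial $x_{i,z_i}x_{i',z_{i'}}$ has a non-zero coefficient in that form. Each $w^j$ is compatible with $Q_{\mathbf w}$.

\begin{lem}\label{lem:compatible}
For at least half of all sequences $\mathbf w$, at most $16^r$ words are compatible with $Q_{\mathbf w}$.
\end{lem}

\begin{proof}
Choose $\mathbf w$ uniformly at random, and fix a word $z$. The sets
\[ A_j=\{i : w^j_i=z_i\}\subset\{1,\dots,r\},\qquad 1\le j\le M, \]
are independent. The word $z$ is compatible with $Q_{\mathbf w}$ exactly when every two-element subset of $\{1,\dots,r\}$ lies in some $A_j$.

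Say that a set $S$ \emph{occurs} if $S=A_j$ for some $j$. Distinct sets can only occur with distinct indices $j$, and $\mathbb P(A_j=S)\le q^{-|S|}$. Hence the probability that all the members of a given family of distinct sets occur is at most the product of the numbers $Mq^{-|S|}$ over the family. For a two-element set this number is $1/4$.

For a family $\mathcal B$ of subsets of size at least three, let $u(\mathcal B)$ be the number of two-element sets contained in no member of $\mathcal B$. Suppose that $z$ is compatible, and let $\mathcal B$ consist of all the sets of size at least three that occur. Then each of these $u(\mathcal B)$ two-element sets must itself occur. Summing over all possible families $\mathcal B$, we get
\begin{equation}\label{eq:covers}
\mathbb P(z\text{ is compatible})\le\sum_{\mathcal B}4^{-u(\mathcal B)}\prod_{S\in\mathcal B}Mq^{-|S|}.
\end{equation}

Put $\eta=4^{(r-3)/(r-1)}$, so that $1\le\eta\le4$ and $\eta^{\binom r2}=(q/8)^r$. Since $u(\mathcal B)\ge\binom r2-\sum_{S\in\mathcal B}\binom{|S|}2$, we have
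\[ 4^{-u(\mathcal B)}\le\eta^{-u(\mathcal B)}\le(8/q)^r\prod_{S\in\mathcal B}\eta^{\binom{|S|}2}. \]
For a set $S$ of size $k$, we have $Mq^{-k}\eta^{\binom k2}=2^{f(k)}$, where
\[ f(k)=2r-2-rk+k(k-1)\frac{r-3}{r-1}. \]
The function $f$ is convex, with $f(3)\le4-r$ and $f(r)=-2-r$. So $f(k)\le4-r$ for $3\le k\le r$. There are at most $2^r$ sets $S$, and \eqref{eq:covers} gives
\[ \mathbb P(z\text{ is compatible})\le(8/q)^r\big(1+2^{4-r}\big)^{2^r}\le e^{16}(8/q)^r. \]
Thus the expected number of compatible words is at most $e^{16}8^r$. By Markov's inequality, their number exceeds $16^r$ with probability at most $e^{16}2^{-r}$, which is less than $1/2$ for $r\ge25$.
\end{proof}

\begin{thmlower}
For every $n\ge2^{30}$ we have $g(n)\ge n^2/\big(3200\,(\log_2n)^2\big)$.
\end{thmlower}

\begin{proof}
Let $r$ be the largest integer with $r2^r\le n$. Then $r\ge25$. Define $q$ and $M$ as above, and put $W=rM$. There are $q^W$ sequences $\mathbf w$. A form with at most $16^r$ compatible words comes from at most $(16^r)^M=16^W$ of them. By Lemma \ref{lem:compatible}, the number of distinct forms $Q_{\mathbf w}$ is therefore at least
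\[ \tfrac12(q/16)^W. \]

Let $m=\lfloor M/200\rfloor$. If $Q_{\mathbf w}$ is a sum of $m$ squares, then its matrix is $X^TX$ for an integer matrix $X$ of size $m\times rq$. The squares of the entries of $X$ add up to $\tr Q_{\mathbf w}=W$. Apply Lemma \ref{lem:count} with $N=mrq$, noting that $W\le2N$ and $N/W\le q/200$. The number of such matrices is at most
\[ (4eq/200)^W<(q/18)^W<\tfrac12(q/16)^W. \]
Hence some $Q_{\mathbf w}$ is not a sum of $m$ squares, and
\[ g(n)\ge g(rq)>M/200=q^2/800. \]
Finally, $2(r+1)q>n$ by the choice of $r$, and $r+1\le\log_2n$. So $q>n/(2\log_2n)$, and the theorem follows.
\end{proof}

\section{Pythagoras numbers}\label{sec:orders}

Let $\K$ be a totally real field of degree $d\ge3$, with ring of integers $\cO_\K$. The real places identify $\K\otimes\R$ with the ring $\R^d$. The trace $\Tr$ is then the sum of the coordinates, and $|\alpha|^2=\Tr\alpha^2$. Let $H$ be the hyperplane of trace zero, and put $n=d-2$. For a real quadratic form $R$ in $n$ variables and $\omega=(\omega_1,\dots,\omega_n)\in H^n$, define
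\[ \Delta_R(\omega)=\det\big(1,\omega_1,\dots,\omega_n,R(\omega)\big), \]
where $R(\omega)$ is evaluated in the ring $\R^d$. This is a homogeneous polynomial on $H^n$.

\begin{lem}\label{lem:generic}
If $R\ne0$, then $\Delta_R$ is not identically zero.
\end{lem}

\begin{proof}
Choose non-zero real numbers $c_1,\dots,c_d$ with sum zero. The bilinear form $\mathbf b(\alpha,\beta)=\sum c_i\alpha_i\beta_i$ is non-degenerate, and $\mathbf b(1,1)=0$. So the hyperplane $U=\{\alpha : \mathbf b(1,\alpha)=0\}$ contains $1$, and the radical of $\mathbf b$ on $U$ is $\R\cdot1$. Hence $\mathbf b$ is non-degenerate on the complement $U\cap H$, which has dimension $n$.

Let $\omega$ be a basis of $U\cap H$, and let $(R_{jk})$ be the matrix of $R$. Then $\Delta_R(\omega)=0$ exactly when $R(\omega)\in U$, that is, when $\sum_{j,k}R_{jk}\,\mathbf b(\omega_j,\omega_k)=0$. As the basis varies, the matrix $(\mathbf b(\omega_j,\omega_k))$ runs through all non-degenerate symmetric matrices of a fixed signature. These form an open set, on which a non-zero linear equation cannot hold identically.
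\end{proof}

\begin{thmorders}
Let $\K$ be a totally real number field of degree $d\ge3$, and let $P(\K)$ be the largest Pythagoras number of an order in $\K$. Then $g(d-2)\le P(\K)\le g(d)$. Hence $P(\K)=d^{2+o(1)}$ as $d\to\infty$, uniformly in $\K$.
\end{thmorders}

\begin{proof}
We recall the argument of \cite{KY21} for the upper bound. If $\theta=(\theta_1,\dots,\theta_d)$ is a $\Z$-basis of an order, then any sum of squares in that order equals $\sum\ell_i(\theta)^2$ for integral linear forms $\ell_i$. Rewrite $\sum\ell_i^2$ with $g(d)$ squares and substitute $\theta$.

For the lower bound, fix a sum of squares $Q=\sum\ell_i^2$ in $n=d-2$ variables that needs $g(n)$ terms. Let $\mathcal F$ be the set of positive semidefinite integral forms $Q'\ne Q$ in $n$ variables with $\tr Q'\le4\tr Q$. This set is finite.

\medskip
\textbf{Step 1: Choosing a nearly orthogonal family of integers.}
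\medskip

By Lemma \ref{lem:generic}, there is a point of $H^n$, as close as we like to an orthonormal family, at which $\Delta_{Q-Q'}$ is non-zero for all $Q'\in\mathcal F$. Dilate it by a large factor, and move each of its $n$ entries to a nearest point of the lattice $\cO_\K\cap H$. The displacement is at most the covering radius of this lattice, and so is negligible compared with the dilation. By homogeneity we obtain $\omega\in(\cO_\K\cap H)^n$ and $\rho>0$ such that
\begin{equation}\label{eq:nonzero}
\Delta_{Q-Q'}(\omega)\ne0\qquad\text{for all }Q'\in\mathcal F,
\end{equation}
and $\rho|\xi|^2\le|\sum\xi_j\omega_j|^2\le4\rho|\xi|^2$ for all $\xi\in\R^n$. It follows that every sum of squares $Q'$ in $n$ variables satisfies
\begin{equation}\label{eq:traces}
\rho\tr Q'\le\Tr Q'(\omega)\le4\rho\tr Q'.
\end{equation}

\medskip
\textbf{Step 2: Defining the order.}
\medskip

Let $\pi$ be the orthogonal projection onto $H$. Put $\Lambda=\pi(\cO_\K)$ and $V=\Z\omega_1+\cdots+\Z\omega_n$, and let $V_\R$ be the real span of $V$. Then $\Lambda$ is a lattice containing $V$. So there is $\varepsilon>0$ such that every point of $\Lambda\setminus V_\R$ has distance at least $\varepsilon$ from $V_\R$. Choose a positive multiple $N$ of the index $[\Lambda\cap V_\R:V]$ with $N^2\varepsilon^2>\Tr Q(\omega)$. Then
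\begin{equation}\label{eq:short}
\gamma\in V+N\Lambda\quad\text{and}\quad|\gamma|^2\le\Tr Q(\omega)\qquad\Longrightarrow\qquad\gamma\in V.
\end{equation}
Indeed, write $\gamma=v+N\lambda$ with $v\in V$ and $\lambda\in\Lambda$. The distance from $N\lambda$ to $V_\R$ is at most $|\gamma|<N\varepsilon$. Thus $\lambda\in\Lambda\cap V_\R$, and $N\lambda\in V$.

The group
\[ \cO=\Z+NV+N^2\cO_\K \]
contains $1$, has finite index in $\cO_\K$, and is closed under multiplication. Hence it is an order. The element $\alpha=N^2Q(\omega)=\sum(N\ell_i(\omega))^2$ is a sum of squares in $\cO$.

\medskip
\textbf{Step 3: Bounding the number of squares from below.}
\medskip

Suppose that $\alpha=\beta_1^2+\cdots+\beta_m^2$ with $\beta_i\in\cO$. The vectors $\gamma_i=\pi(\beta_i)/N$ lie in $V+N\Lambda$, and
\[ \sum_i|\gamma_i|^2\le N^{-2}\sum_i|\beta_i|^2=\Tr Q(\omega). \]
By \eqref{eq:short}, we have $\gamma_i=\mu_i(\omega)$ for integral linear forms $\mu_i$. Put $Q'=\mu_1^2+\cdots+\mu_m^2$. The last inequality says that $\Tr Q'(\omega)\le\Tr Q(\omega)$, so $\tr Q'\le4\tr Q$ by \eqref{eq:traces}.

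Now $\beta_i/N=r_i+\mu_i(\omega)$ for some $r_i\in\R$. Squaring and adding gives
\[ Q(\omega)-Q'(\omega)=\sum_ir_i^2+2\sum_ir_i\mu_i(\omega), \]
which lies in the span of $1,\omega_1,\dots,\omega_n$. Hence $\Delta_{Q-Q'}(\omega)=0$, and \eqref{eq:nonzero} forces $Q'=Q$. So $Q$ is a sum of $m$ squares, and $m\ge g(n)$.

The last assertion of the theorem now follows from Theorems \ref{thm:upper} and \ref{thm:lower}.
\end{proof}

\section{Questions}\label{sec:questions}

The cone of positive semidefinite forms has dimension $n(n+1)/2$. Our bounds lie on either side of this number.

\begin{question}\label{q:order}
What is the exact order of magnitude of $g(n)$? Is $g(n)=O(n^2)$?
\end{question}

Theorem \ref{thm:lower} is proved by counting, and it does not exhibit a form.

\begin{question}
Is there an explicit sequence of sums of squares in $n$ variables that need $n^{2-o(1)}$ terms?
\end{question}

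By Remark \ref{rem:CS} and \cite{CS89}, the function $\phi(s)$ lies between $s^{1/2-o(1)}$ and $O(s)$.

\begin{question}
Is $\phi(s)=s^{1-o(1)}$?
\end{question}

Finally, the orders constructed in Section \ref{sec:orders} have very large index in $\cO_\K$.

\begin{question}
How large can the Pythagoras number of the maximal order $\cO_\K$ be, for a totally real field $\K$ of degree $d$?
\end{question}

\begin{thebibliography}{DGPY20}

\bibitem[Bab86]{Bab86}
L.~Babai.
\newblock On Lov\'asz' lattice reduction and the nearest lattice point problem.
\newblock {\em Combinatorica}, 6:1--13, 1986.

\bibitem[BCIL19]{BCIL19}
C.~N. Beli, W.~K. Chan, M.~I. Icaza, and J.~Liu.
\newblock On a Waring's problem for integral quadratic and Hermitian forms.
\newblock {\em Trans. Amer. Math. Soc.}, 371:5505--5527, 2019.

\bibitem[CS89]{CS89}
J.~H. Conway and N.~J.~A. Sloane.
\newblock Low-dimensional lattices V. Integral coordinates for integral lattices.
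\newblock {\em Proc. Roy. Soc. London Ser. A}, 426:211--232, 1989.

\bibitem[DGPY20]{DGPY20}
L.~Ducas, S.~Galbraith, T.~Prest, and Y.~Yu.
\newblock Integral matrix Gram root and lattice Gaussian sampling without floats.
\newblock In {\em Advances in Cryptology -- EUROCRYPT 2020}. Springer, 2020.

\bibitem[HKK78]{HKK78}
J.~S. Hsia, Y.~Kitaoka, and M.~Kneser.
\newblock Representations of positive definite quadratic forms.
\newblock {\em J. Reine Angew. Math.}, 301:132--141, 1978.

\bibitem[Hoe63]{Hoe63}
W.~Hoeffding.
\newblock Probability inequalities for sums of bounded random variables.
\newblock {\em J. Amer. Statist. Assoc.}, 58:13--30, 1963.

\bibitem[Ica96]{Ica96}
M.~I. Icaza.
\newblock Sums of squares of integral linear forms.
\newblock {\em Acta Arith.}, 74:231--240, 1996.

\bibitem[Kle00]{Kle00}
P.~Klein.
\newblock Finding the closest lattice vector when it's unusually close.
\newblock In {\em Proceedings of the Eleventh ACM--SIAM Symposium on Discrete Algorithms}, pages 937--941, 2000.

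\bibitem[Ko37]{Ko37}
C.~Ko.
\newblock On the representation of a quadratic form as a sum of squares of linear forms.
\newblock {\em Quart. J. Math. Oxford}, 8:81--98, 1937.

\bibitem[KO97]{KO97}
M.-H. Kim and B.-K. Oh.
\newblock Representations of positive definite senary integral quadratic forms by a sum of squares.
\newblock {\em J. Number Theory}, 63:89--100, 1997.

\bibitem[KO05]{KO05}
M.-H. Kim and B.-K. Oh.
\newblock Representations of integral quadratic forms by sums of squares.
\newblock {\em Math. Z.}, 250:427--442, 2005.

\bibitem[KrY23]{KrY23}
J.~Kr\'asensk\'y and P.~Yatsyna.
\newblock On quadratic Waring's problem in totally real number fields.
\newblock {\em Proc. Amer. Math. Soc.}, 151:1471--1485, 2023.

\bibitem[KSS99]{KSS99}
M.~Karo\'nski, E.~R. Scheinerman, and K.~B. Singer-Cohen.
\newblock On random intersection graphs: the subgraph problem.
\newblock {\em Combin. Probab. Comput.}, 8:131--159, 1999.

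\bibitem[KY21]{KY21}
V.~Kala and P.~Yatsyna.
\newblock Lifting problem for universal quadratic forms.
\newblock {\em Adv. Math.}, 377:107497, 2021.

\bibitem[Lin84]{Lin84}
D.~A. Lind.
\newblock The entropies of topological Markov shifts and a related class of algebraic integers.
\newblock {\em Ergodic Theory Dynam. Systems}, 4:283--300, 1984.

\bibitem[LLS90]{LLS90}
J.~C. Lagarias, H.~W. Lenstra, Jr., and C.~P. Schnorr.
\newblock Korkin--Zolotarev bases and successive minima of a lattice and its reciprocal lattice.
\newblock {\em Combinatorica}, 10:333--348, 1990.

\bibitem[Mor30]{Mor30}
L.~J. Mordell.
\newblock A new Waring's problem with squares of linear forms.
\newblock {\em Quart. J. Math. Oxford}, 1:276--288, 1930.

\bibitem[Mor37]{Mor37}
L.~J. Mordell.
\newblock The representation of a definite quadratic form as a sum of two others.
\newblock {\em Ann. of Math.}, 38:751--757, 1937.

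\bibitem[Sch80]{Sch80}
R.~Scharlau.
\newblock On the Pythagoras number of orders in totally real number fields.
\newblock {\em J. Reine Angew. Math.}, 316:208--210, 1980.

\bibitem[Thu14]{Thu14}
W.~P. Thurston.
\newblock Entropy in dimension one.
\newblock In {\em Frontiers in Complex Dynamics}. Princeton University Press, 2014.

\bibitem[Ver18]{Ver18}
R.~Vershynin.
\newblock {\em High-Dimensional Probability}.
\newblock Cambridge University Press, 2018.

\bibitem[Yaz22]{Yaz22}
M.~Yazdi.
\newblock Non-negative integral matrices with given spectral radius and controlled dimension.
\newblock {\em Ergodic Theory Dynam. Systems}, 42, 2022.

\end{thebibliography}

\end{document}
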